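\documentclass{article}
\usepackage{amsmath,amssymb,theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\G{\mathsf{G}}
\def\X{\mathsf{X}}
\def\C{\mathsf{C}}
\def\qed{{\hfill $\Diamond$}\medskip}
\def\pf{\noindent{\em Proof.} }

\begin{document}

\title{Piecewise integral homeomorphisms, toric blow-ups, and a finitely presented simple group acting on the 2-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Thompson's group $T$ is the group of orientation preserving, piecewise integral projective homeomorphisms of the circle. We prove that the corresponding group of homeomorphisms of the 2-sphere is finitely presented and simple. It contains $\mathrm{SL}_3(\Z)$ and has no nontrivial action on the circle. As a consequence, the automorphism group of the free abelian lattice-ordered group of rank 3 is finitely presented.

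The main step concerns smooth toric threefolds: all relations among toric blow-ups and flops are generated by relations of length at most 7.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Piecewise integral homeomorphisms}

A homeomorphism of $\R^n$ is {\em piecewise integral} if it agrees with an element of $\mathrm{GL}_n(\Z)$ on each cone of some complete rational fan. These homeomorphisms form a group $\G_n$, which acts faithfully on the sphere $S^{n-1}$ of rays. Let
$$\G_n^+\subset \G_n$$
be the orientation preserving subgroup. The groups arise in several subjects:
\begin{enumerate}
\item[(i)] Piecewise integral projective structures were introduced by Thurston, who used them to describe Thompson's groups \cite[Section 7]{CFP}. The group $\G_2^+$ is isomorphic to Thompson's group $T$, one of the first examples of an infinite, finitely presented, simple group.
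\item[(ii)] The tropicalizations of the birational maps of the plane which preserve $d\log x\wedge d\log y$ form the group $\G_2^+$, see \cite{Us}.
\item[(iii)] By Beynon's duality \cite{Be}, $\G_n$ is the automorphism group of the free abelian lattice-ordered group on $n$ generators.
\end{enumerate}

Example (i) raises a basic question: {\em do the finiteness properties and the simplicity of $T$ persist in higher dimensions?} The question of finite generation is usually attributed to Thurston. Brin's higher dimensional Thompson groups \cite{Brin} act on Cantor sets, where an element can be cut into pieces without regard for continuity. Groups of piecewise linear homeomorphisms of cubes have been studied by Calegari and Rolfsen \cite{CR}. To our knowledge, the finite presentability of $\G_n$ has not previously been decided for any $n\geq 3$.

\subsection{The 2-sphere}

We answer the question for $S^2$.

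\begin{theorem}\label{fp}
The group $\G_3$ is finitely presented.
\end{theorem}

\begin{theorem}\label{simple}
The group $\G_3^+$ is simple.
\end{theorem}

The group $\G_3^+$ contains $T$, acting on the first two coordinates. It also contains $\mathrm{SL}_3(\Z)$, all of whose actions on the circle have finite image by a theorem of Witte \cite{Wi}.

\begin{corollary}
The group $\G_3^+$ is an infinite, finitely presented, simple group which acts faithfully and minimally on $S^2$. Every action of $\G_3^+$ on $S^1$ by homeomorphisms is trivial.
\end{corollary}

\begin{corollary}
The automorphism group of the free abelian lattice-ordered group on 3 generators is finitely presented.
\end{corollary}

\subsection{Relations among blow-ups}

The standard approach to $T$ rests on a fact about toric surfaces: a unimodular subdivision of a 2-dimensional cone is obtained by blow-ups, in a way which is unique up to reordering. Both existence and uniqueness fail for threefolds. The weak factorization theorem \cite{Da,Mo,Wl} says that any two unimodular subdivisions are joined by blow-ups and blow-downs. For Theorem \ref{fp}, we must also control the relations among such factorizations.

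Let $K$ be a triangulation of $S^2$. In Section \ref{cx}, we define a 2-complex $\X(K)$. The vertices are the unimodular subdivisions of the cone over $K$, and the edges are blow-ups and Atiyah flops. A 2-cell is attached along every closed path of length at most 7.

\begin{theorem}\label{rel}
The complex $\X(K)$ is connected and simply connected.
\end{theorem}

The proof, given in Section \ref{secrel}, is by descending induction on the determinants of edges under a projection to $\Z^2$. The measure goes back to Morelli \cite{Mo}. Tschinkel and Zhang \cite{TZ} recently used a descending induction on the same measure to prove Oda's strong factorization conjecture in dimension 3, and we borrow that strategy from them. Their theorem produces a path between two fans, while we must contract a loop. Where they make the edges of top weight common to both fans, we remove these edges from the whole loop. We also use the longest edge bisection rule of Rivara \cite{Ri} and the commutation relation for two blow-ups studied by da Silva and Karu \cite{DK}.

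Theorem \ref{fp} is deduced in Section \ref{secfp} by a filtration argument in the manner of Brown \cite{Br2}. Theorem \ref{simple} is proven in Section \ref{secsimple}. It uses the commutator method of Higman and Epstein \cite{Ep,Hi} and a theorem of Gaifullin \cite{Ga} on cycles of bistellar moves.

Our arguments use the geometry of surfaces throughout, and we leave the higher dimensional cases open.

\vspace{8pt}
\noindent{\bf Question A.} {\em Is $\G_n$ finitely presented for $n\geq 4$? Is $\G_3$ of type $F_\infty$?}

\section{Marked triangulations}

\subsection{Definitions}

A {\em triangulation} is a finite simplicial complex $K$ homeomorphic to $S^2$. Let $V$ be the vertex set, and let
$$\C(K)\subset \R^V$$
be the union of the coordinate cones spanned by the simplices of $K$.

A {\em subdivision} of $K$ will always mean a fan $\Sigma$ with support $\C(K)$ whose cones are generated by parts of bases of $\Z^V$. We identify rays with their primitive generators and speak of the vertices, edges, and triangles of $\Sigma$. Then $\Sigma$ is itself a triangulation, and there is a canonical identification $\C(\Sigma)=\C(K)$ which respects lattice points. By toric resolution of singularities, finitely many rational fans with support $\C(K)$ have a common refinement which is a subdivision.

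A {\em marked triangulation} is a triangulation $K$ together with a homeomorphism
$$\phi:\C(K)\rightarrow \R^3$$
which is given, on each triangle of some subdivision, by an isomorphism of lattices. Marked triangulations are considered up to simplicial isomorphisms commuting with the markings. The triangles of a marked triangulation are understood to carry the restriction of $\phi$.

Subdivisions inherit markings, and finitely many marked triangulations have a common subdivision. The group $\G_3$ acts on marked triangulations by composition. The stabilizer of $K$ is the finite group $\mathrm{Aut}(K)$. Two marked triangulations lie in the same orbit exactly when they are isomorphic as simplicial complexes.

\subsection{Moves}

We use three moves and their inverses:
\begin{enumerate}
\item[$\bullet$] The {\em bisection} of an edge $xy$ is the star subdivision at $x+y$. The two new edges joining $x+y$ to the opposite vertices are the {\em spokes} of $xy$.
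\item[$\bullet$] The {\em starring} of a triangle $xyz$ is the star subdivision at $x+y+z$.
\item[$\bullet$] Let $xyp$ and $xyq$ be triangles of $K$ for which $pq$ is not an edge. The {\em flip} replaces $xy$ by $pq$ and yields a triangulation $K'$. The bisections of $xy$ in $K$ and of $pq$ in $K'$ are the same simplicial complex. We obtain an identification $\C(K)=\C(K')$, by which a marking of $K$ determines a marking of $K'$.
\end{enumerate}

To {\em expand} a flip is to replace it by the path through the common bisection. Two moves which change no common triangle commute, provided both compositions are defined.

If $p+q=x+y$ in a subdivision of $K$, the flip is again a subdivision of $K$. We call such a flip a {\em flop}, with {\em corners} $x,y,p,q$ and {\em diagonals} $xy$ and $pq$.

\subsection{The complexes}\label{cx}

The vertices of $\X(K)$ are the subdivisions of $K$. The edges are the bisections, starrings, and flops. A 2-cell is attached along every closed edge path of length at most 7.

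The vertices of $\X$ are all marked triangulations. The edges are the bisections, starrings, and flips. A 2-cell is attached along every closed edge path of length at most 16. The complex $\X$ is locally finite and carries an action of $\G_3$. A marking of $K$ determines an inclusion $\X(K)\subset \X$.

The following observation will be used twice. Suppose a terminating rule specifies certain moves as allowed, and any two distinct allowed moves at a vertex are completed to a square by allowed moves. Then, by induction, all maximal sequences of allowed moves from a given vertex have the same length and endpoint, and are homotopic.

\section{Relations among blow-ups}\label{secrel}

\subsection{Weights}

Fix a triangulation $K$. The dual graph is cubic and bridgeless, so it has a perfect matching by Petersen's theorem. After deleting the corresponding edges of $K$, we obtain a plane graph with quadrilateral faces, which is bipartite. Hence the vertices of $K$ can be colored with two colors so that every triangle has both. By sending the colors to $(1,0)$ and $(0,1)$, we define a proper linear map
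$$\pi:\C(K)\rightarrow \R^2_{\geq 0}\,.$$
The lattice of every triangle of $K$ maps onto $\Z^2$. Let
$$[x,y]=\det(\pi x,\pi y)\,.$$

The {\em weight} of an edge $xy$ of a subdivision is $|[x,y]|$. The halves of a bisected edge have the same weight as the edge. The {\em multiplicity} of a vertex $x$ is the divisibility of $\pi x$ in $\Z^2$. The {\em shadow} of a set of vertices (or of an edge, a triangle, or a flop) is the cone spanned by their images under $\pi$.

Let $m\geq 1$. An {\em $m$-loop} is a closed edge path in $\X(K)$, possibly constant, whose subdivisions have only edges of weight at most $m$. A vertex or edge {\em occurs} in a loop if it belongs to one of these subdivisions. Homotopies of loops are free.

\begin{lemma}\label{basic}
The following properties hold.
\begin{enumerate}
\item[(i)] The three weights of a triangle have greatest common divisor 1.
\item[(ii)] An edge lying in the 1-skeleton of $K$ has weight 0 or 1.
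\item[(iii)] The multiplicity of a vertex divides the weights of the incident edges, and these are not all 0.
\item[(iv)] If a flop in an $m$-loop has a diagonal of weight $m$, then the flop and the diagonal have the same shadow.
\end{enumerate}
\end{lemma}

\pf The images of the vertices of a triangle generate $\Z^2$, which gives (i) and (iii). An edge of $K$ is mapped either to a ray or isomorphically onto the quadrant, which gives (ii). For (iv), let $[x,y]=m$ and $p+q=x+y$. Then
$$[x,p]+[x,q]=[p,y]+[q,y]=m\,.$$
All four terms are at most $m$ and therefore nonnegative. \qed

\subsection{Wide edges}\label{wide}

We will call a shadow {\em wide} in one of two senses:
\begin{enumerate}
\item[(a)] its interior contains one of finitely many given rational rays,
\item[(b)] its angle exceeds a given $\theta>0$.
\end{enumerate}
Pairs of vectors, edges, triangles, and flops are wide if their shadows are.

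In either sense, only finitely many pairs of lattice points $x,y\in \C(K)$ with $|[x,y]|\leq m$ are wide. In case (a), the primitive vector of a given ray is $\alpha\,\pi x+\beta\,\pi y$ with $\alpha,\beta\geq 1/m$. In case (b), the product of the lengths of $\pi x$ and $\pi y$ is at most $m/\sin\theta$.

\begin{proposition}\label{push}
An $m$-loop without wide flops is homotopic to an $m$-loop in which no wide edge occurs.
\end{proposition}

\pf Let $\mu(\Sigma)$ be the number of wide pairs with $|[x,y]|\leq m$ which lie in a common cone of $\Sigma$. Refinement does not increase $\mu$. A flop which is not wide leaves all wide triangles unchanged, and so preserves $\mu$.

Suppose the maximum of $\mu$ on the loop is positive. Among the subdivisions attaining the maximum, choose one with the fewest vertices. Consider the maximal segment of the loop which contains it and consists of flops. Unless the segment is the entire loop, the next move at each end is a bisection or a starring: an inverse move would contradict our choice.

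In the chosen subdivision, let $g=xy$ be a wide edge of greatest angle and, among these, of greatest weight. The two triangles on $g$ are wide, so they belong to every subdivision of the segment. Let $xyz$ be either of them. The ray of $\pi z$ lies in the shadow of $g$. After changing the sign of the bracket if necessary,
$$[x,y]>0\,,\qquad [x,z]\geq 0\,,\qquad [z,y]\geq 0\,.$$
The spoke of $g$ ending at $z$ satisfies
\begin{equation}\label{spoke}
[x+y,z]=[x,z]-[z,y]\,,
\end{equation}
so its weight is at most $m$. If equality holds, one of $xz$ and $zy$ has weight 0, and the other has weight $m$ and the same shadow as $g$. Then $g$ also has weight $m$, and $m=1$ by Lemma \ref{basic}(i).

We bisect $g$ throughout the segment. It remains to reconnect the ends. Let $\Sigma$ be an end, and let $f:\Sigma\rightarrow \Sigma_f$ be the next move. Subscripts record moves in the order performed. We replace
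$$\Sigma_g\leftarrow \Sigma\rightarrow \Sigma_f$$
by a homotopic path, according to four cases.
\begin{enumerate}
\item[(i)] If $f$ is the bisection of $g$, we use the constant path.
\item[(ii)] If $f$ changes neither triangle on $g$, we pass through $\Sigma_{gf}=\Sigma_{fg}$.
\item[(iii)] If $f$ is the starring of $xyz$, we pass through $\Sigma_{fg}$, which is obtained from $\Sigma_g$ by bisecting the spoke $(x+y,z)$.
\item[(iv)] If $f$ is the bisection of another side of $xyz$, say $xz$, we pass through $\Sigma_{gf}$ and $\Sigma_{fg}$. These differ by the flop with diagonals $(x+y,z)$ and $(x+z,y)$. If the flop is wide, we expand it. Otherwise, expansion is optional.
\end{enumerate}

Apart from the spokes of $g$ and halves of edges, the only new edge is $(x+y,x+z)$ in case (iv). We have
\begin{equation}\label{mid}
[x+y,x+z]=[x,z]-[x+z,y]\,.
\end{equation}
The last bracket is the weight of an edge of $\Sigma_f$ and lies between $1$ and $m$. So the result is an $m$-loop without wide flops.

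Every new subdivision refines a member of the segment and does not contain $g$, and therefore has smaller $\mu$. The number of places where the maximum is attained has dropped. After finitely many steps, $\mu$ vanishes on the loop. \qed

We record three features of each step of the procedure:
\begin{enumerate}
\item[(P1)] The only new vertices are $x+y$ and, if the flop of case (iv) is expanded, $x+y+z$. The only new flops are those of case (iv).
\item[(P2)] If $m\geq 2$, the spokes of $g$ have weight less than $m$.
\item[(P3)] The edge $(x+y,x+z)$ has weight $m$ only if a wide edge of weight $m$ already occurs. Indeed, \eqref{mid} then forces $[x,z]=0$, so the edge $(x+z,y)$ has weight $m$ and the same shadow as $g$.
\end{enumerate}

\subsection{Heavy vertices}

Let $m\geq 2$. By Lemma \ref{basic}(iii), the vertices occurring in an $m$-loop have multiplicity at most $m$. A vertex of multiplicity $m$ is {\em heavy}. Our first goal is to remove all heavy vertices.

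Let $r\in \Z^2_{\geq 0}$ be primitive. A loop is {\em $r$-adapted} if no edge occurring in it has $r$ in the interior of its shadow. A vertex $y$ is {\em next to} $r$ if $|\det(r,\pi y)|=1$. Such a vertex has multiplicity 1.

\begin{lemma}\label{one}
Let $v$ be a vertex with $\pi v=mr$ which occurs in an $r$-adapted $m$-loop and is not a corner of any of its flops. The loop is homotopic to an $r$-adapted $m$-loop in which $v$ does not occur. All new vertices are next to $r$. The corners of each new flop are next to $r$ and project to one side of $r$.
\end{lemma}

\pf We divide the argument into three steps.

\medskip
\noindent{\em Step 1. The star of $v$.} Let $\Sigma$ be a subdivision of the loop which contains $v$. Since $m\geq 2$, the vertex $v$ is interior either to a triangle of $K$ or to an edge of $K$ with ends of the same color. Near $v$, the inverse image of the ray of $r$ is therefore a plane. By adaptedness, it is a union of cones of $\Sigma$.

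So $v$ has exactly two neighbors $p$ and $q$ in the plane, with
$$\pi p=ar\,,\qquad \pi q=br\,.$$
All other neighbors of $v$ are next to $r$, by the bound on weights. By Lemma \ref{basic}(i), $a$ and $b$ are prime to $m$, and hence less than $m$. Since $p+q\in \Z v$, we conclude
$$p+q=v\,,\qquad a+b=m\,.$$

On each of the two sides of the plane, list the remaining neighbors of $v$ in order from $p$ to $q$ as $y_1,\ldots,y_k$, where $k\geq 1$. Unimodularity gives $y_{i+1}-y_i=q+cv$ for an integer $c$. The edge $y_iy_{i+1}$ has weight $|b+cm|\leq m$, so
$$y_{i+1}-y_i\in\{-p,\,q\}\,.$$
We record the steps as a word of length $k-1$ in the letters $P$ (for $-p$) and $Q$ (for $q$).

\medskip
\noindent{\em Step 2. Reduction.} The following moves, on either side, are {\em reductions}:
\begin{enumerate}
\item[$\bullet$] If $y_i$ lies between the letters of a factor $PQ$, bisect $vy_i$. The factor becomes $QP$.
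\item[$\bullet$] If the word begins with $Q$, then $p+y_2=v+y_1$. Flop $vy_1$. The initial $Q$ is deleted.
\item[$\bullet$] If the word ends with $P$, then $q+y_{k-1}=v+y_k$. Flop $vy_k$. The final $P$ is deleted.
\end{enumerate}
When both words are empty, a last reduction removes $v$ by undoing the bisection of $pq$.

Reductions take place inside the star of $v$. They preserve adaptedness and create only edges of weights $0$, $a$, $b$, and $m$. They terminate, and distinct reductions commute. We obtain a subdivision $R(\Sigma)$ without $v$ and a path from $\Sigma$ to $R(\Sigma)$ which is unique up to homotopy. If $v\notin\Sigma$, let $R(\Sigma)=\Sigma$.

\medskip
\noindent{\em Step 3. Compatibility with moves.} For each move $f:\Sigma\rightarrow\Sigma'$ of the loop, we must show that the resulting path from $R(\Sigma)$ to $R(\Sigma')$ is homotopic to a path with the properties of the Lemma.

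If $f$ creates or removes $v$, then $f$ is the last reduction or its inverse, and the constant path will do. If $f$ changes no triangle at $v$, then $f$ commutes with all reductions and joins $R(\Sigma)$ to $R(\Sigma')$.

Otherwise, $f$ is not a flop, and we may assume $\Sigma'$ refines $\Sigma$. The new vertex is a neighbor of $v$. Since Step 1 applies to $\Sigma'$, the move $f$ is a reduction or, up to the symmetry between $p$ and $q$, one of the following.
\begin{enumerate}
\item[(i)] The word is empty, and $f$ bisects $vy_1$. Then $R(\Sigma')$ is the starring of the triangle $pqy_1$ of $R(\Sigma)$. Once the other side is reduced, the homotopy is a square.
\item[(ii)] The word begins with $Q$, and $f$ bisects $vy_1$. Then $f$ is homotopic to the flop of $vy_1$ followed by the bisection of $py_2$. The first move is a reduction, and the second is of type (iii).
\item[(iii)] The move $f$ bisects $py_1$, and so adds an initial $P$ to the word.
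\end{enumerate}

We treat (iii) by induction on the length of the reduction of $\Sigma$. Every reduction of $\Sigma$ on the other side, and every reduction on the given side except the deletion of an initial $Q$, commutes with $f$ and is also a reduction of $\Sigma'$. So we may assume the other word is empty and the given word is $Q^{k-1}$.

If $k=1$, the word of $\Sigma'$ is $P$. Then $R(\Sigma')$ is the bisection of $py_1$ in $R(\Sigma)$, and the homotopy is a cell of length 5.

If $k\geq 2$, apply the following four moves to $\Sigma$:
\begin{enumerate}
\item[(1)] flop $vy_1$ to $py_2$,
\item[(2)] bisect $py_1$,
\item[(3)] bisect $py_2$,
\item[(4)] flop $(y_1+p,\,y_2)$ to $(y_1,\,y_2+p)$.
\end{enumerate}
Since $y_2+p=y_1+v$, the result is also obtained from $\Sigma'$ by two reductions: the bisection of $vy_1$ and the flop of $(v,\,y_1+p)$. We have a cell of length 7. The only edge not already accounted for is $(y_1+p,\,y_2)$, of weight $|a-b|<m$.

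Move (1) is a reduction. Moves (2) and (4) change no triangle at $v$. Move (3) is of type (iii) and is covered by the induction hypothesis. The corners of the flop (4) are next to $r$ on one side, as required. \qed

\begin{proposition}\label{heavy}
For $m\geq 2$, an $m$-loop is homotopic to an $m$-loop in which no heavy vertex occurs.
\end{proposition}

\pf First, expand all flops. For $u\in\Z^2_{\geq 0}$, let $|u|$ be the sum of the coordinates. A lattice vector in the interior of a unimodular cone of the quadrant has greater norm than both generators.

Among the primitive vectors $r$ over whose rays a heavy vertex occurs, choose one of greatest norm. We maintain the following condition:
\begin{enumerate}
\item[$(*)$] No flop of the loop has a heavy corner, and all lattice vectors interior to the shadow of a flop have norm greater than $|r|$.
\end{enumerate}

Apply Proposition \ref{push} in sense (a) to the ray of $r$, expanding every new flop. The loop becomes $r$-adapted. Let $u$ be a new heavy vertex, with $\pi u=mr'$. In the notation of Section \ref{wide}, we claim
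\begin{equation}\label{parents}
\det(\pi x,r')=\det(r',\pi y)=1\,.
\end{equation}

By (P1), there are two cases. If $u=x+y$, then $[x,u]=[u,y]=[x,y]$ is a positive multiple of $m$, so equals $m$. If $u=x+y+z$, then $[u,z]=[x+y,z]$ is a multiple of $m$, and so vanishes by (P2). Hence $\pi(x+y)$ lies on the ray of $r'$. The two determinants in \eqref{parents} are therefore equal and positive, and they equal 1 since $uy$ is an edge of weight at most $m$.

Since $r$ is interior to the shadow of $xy$, equation \eqref{parents} implies $r'=r$ or $|r'|<|r|$.

Next, remove the heavy vertices over the ray of $r$ one at a time by Lemma \ref{one}. No heavy vertex is created. The shadow of each new flop lies in a unimodular cone with $r$ as a generator, so $(*)$ is preserved. We have cleared the ray of $r$, and new heavy vertices have appeared only over rays of smaller norm. The process therefore terminates. \qed

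\subsection{Edges of top weight}

\begin{proposition}\label{top}
For $m\geq 2$, an $m$-loop is homotopic to an $(m-1)$-loop.
\end{proposition}

\pf By Proposition \ref{heavy}, we may assume no heavy vertex occurs. We argue by induction on the number of distinct edges of weight $m$ which occur. By Lemma \ref{basic}(iii), no heavy vertex can be created unless a new edge of weight $m$ is created.

Let $e=xy$ be an edge of weight $m$ whose shadow has the greatest angle $\theta$. Expand all flops which have no diagonal of weight $m$. By Lemma \ref{basic}(iv), the remaining flops are not wide in sense (b).

Apply Proposition \ref{push}, expanding only the wide flops. No edge of weight $m$ is wide, and no wide flop has a diagonal of weight $m$. By (P2) and (P3), no new edge of weight $m$ is created. So we may assume every edge which occurs has angle at most $\theta$.

Let $\Sigma$ be a subdivision of the loop containing $e$, with triangles $xyp$ and $xyq$. Normalize by $[x,y]=m$. The ray of $\pi p$ lies in the shadow of $e$, so $0\leq [x,p]\leq m$. If $[x,p]$ were $0$ or $m$, then $x$ would be heavy, since $\pi x,\pi y,\pi p$ generate $\Z^2$. By symmetry,
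\begin{equation}\label{strict}
0<[x,p],\ [p,y],\ [x,q],\ [q,y]<m\,.
\end{equation}

By Lemma \ref{basic}(ii), both triangles lie in a single triangle of $K$. By unimodularity, $p$ and $q$ are determined by $e$ modulo $\Z x+\Z y$, and $p+q\in \Z x+\Z y$. The inequalities \eqref{strict} then show that $p$ and $q$ are independent of $\Sigma$, and that
$$p+q=x+y\,.$$
Hence $e$ can be flopped. The new edge $pq$ has weight
$$\big|\,[p,y]-[x,p]\,\big|<m\,.$$

We flop $e$ in every subdivision of the loop which contains it. A move between two such subdivisions leaves $xyp$ and $xyq$ unchanged, and so commutes with the flop. Consider a move which removes $e$. We first exclude the removal of an end of $e$, say $x$:
\begin{enumerate}
\item[$\bullet$] If $e$ were half of a bisected edge, that edge would have angle greater than $\theta$.
\item[$\bullet$] If $e$ were a spoke of a bisection or a new edge of a starring, we would have $x=p+q$ or $x=y+p+q$.
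\end{enumerate}
So the move is the flop of $e$ or the bisection of $e$. We replace the first by the constant path and the second by the bisection of $pq$. The new loop is homotopic to the old one, and $e$ no longer occurs. \qed

\subsection{Proof of Theorem \ref{rel}}

By Proposition \ref{top}, every loop is homotopic to a 1-loop, in which we expand all flops. Every vertex has multiplicity 1, and the shadow of every edge is a ray or a unimodular cone. Choose a unimodular fan $\Delta$, with support the quadrant, whose rays include the shadows of all vertices which occur.

Apply Proposition \ref{push} in sense (a) to the rays of $\Delta$, expanding only the wide flops. By (P1) and Lemma \ref{basic}(iv), each new vertex is the sum of the ends of a wide edge of weight 1. A nontrivial unimodular subdivision of a 2-dimensional unimodular cone contains the ray through the sum of the generators. So all vertices continue to lie over rays of $\Delta$.

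We obtain a loop in the set $\mathcal{F}$ of subdivisions whose vertices have multiplicity 1 and whose triangles map onto cones of $\Delta$. The vertices of a member of $\mathcal{F}$ are exactly the lattice points of $\C(K)$ over the primitive generators of $\Delta$. Hence all moves of the loop are flops.

The part of a triangle of $K$ lying over a 2-dimensional cone of $\Delta$ is the cone over a lattice trapezoid of width 1 (possibly a triangle). A member of $\mathcal{F}$ is a choice of triangulation of each trapezoid, using all its lattice points. Such a triangulation is a word in two letters, recording on which of the two parallel sides the successive triangles have an edge. Flops exchange adjacent distinct letters.

The exchanges which move a word toward alphabetical order commute and terminate in the same word. So $\mathcal{F}$ spans a connected and simply connected subcomplex, and the loop is contractible.

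Finally, apply the argument to two constant loops, with the same fan $\Delta$ for both. We conclude that $\X(K)$ is connected. \qed

\section{Finite presentation}\label{secfp}

\subsection{The complex of marked triangulations}

\begin{proposition}\label{sc}
The complex $\X$ is connected and simply connected.
\end{proposition}

\pf Let $M$ be a subdivision of a marked triangulation $K$. By Theorem \ref{rel}, paths in $\X(K)$ determine a single homotopy class $p(K,M)$ of paths from $K$ to $M$. Since common subdivisions exist, $\X$ is connected. If $L$ subdivides $K$ and $M$ subdivides $L$, then $\X(L)\subset \X(K)$, so
$$p(K,L)\,p(L,M)=p(K,M)\,.$$

Given a loop in $\X$, expand all flips and choose a common subdivision $M$ of its vertices. Each edge of the loop, from $K$ to $L$, is homotopic to $p(K,M)\,p(L,M)^{-1}$. So the loop is contractible. \qed

The action of $\G_3$ on $\X$ is not cocompact. Let $|K|$ be the number of vertices of $K$, and let
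$$\X_k\subset \X$$
be the full subcomplex defined by $|K|\leq k$. The action on $\X_k$ is cocompact. We will show that $\X_k$ is connected and simply connected for large $k$.

\subsection{Deletions}

Let $|K|\geq 5$, and let $v$ be a vertex of degree at most 6. If $a_1,a_2,a_3,a_4$ are distinct consecutive neighbors of $v$, then $a_1a_3$ and $a_2a_4$ cannot both be edges, by planarity. So one of $va_2$ and $va_3$ can be flipped. After at most three flips, $v$ has degree 3 and can be removed by undoing a starring. We call such a path
$$r:K\rightarrow K^r$$
a {\em deletion}. It has length at most 4, lies in $\X_{|K|}$, and ends in $\X_{|K|-1}$.

The same deletion {\em applies} to any marked triangulation with at least 5 vertices which contains the triangles of the star of $v$ and in which the pairs of vertices joined by the flips are not already edges. A deletion is {\em independent} of a subgraph $Z\subset \X$ if it applies to every vertex of $Z$. It then commutes with the moves of $Z$, and carries each path $a$ in $Z$ to a path $a^r$ of the same length. Two deletions are independent of each other exactly when their stars have no common triangle and their flips join different pairs of vertices.

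\begin{lemma}\label{many}
There is a constant $n_0$ with the following property. If $|K|\geq n_0$ and $Z$ is a connected subgraph containing $K$ with at most 16 edges, then some deletion is independent of $Z$.
\end{lemma}

\pf The average degree of $K$ is less than 6, and all degrees are at least 3. So more than a quarter of the vertices have degree at most 6. For large $|K|$, we can choose 129 of them which are pairwise nonadjacent.

Delete these vertices in succession. The star of each is unchanged by the earlier deletions, and the edges created by flips are never removed. We obtain 129 pairwise independent deletions which apply to $K$.

A move removes at most 4 triangles and creates at most 4 edges, so it obstructs at most 8 of the deletions. The moves of $Z$ obstruct at most 128. \qed

\begin{proposition}\label{retract}
For $k\geq n_0+8$, there is a functor of edge path groupoids
$$F:\Pi(\X_k)\rightarrow \Pi(\X_{k-1})$$
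whose composition with the natural functor $\Pi(\X_{k-1})\rightarrow\Pi(\X_k)$ is the identity.
\end{proposition}

\pf Paths are composed from left to right, and all equalities are homotopies in $\X_{k-1}$. Two independent deletions bound a rectangle of length at most 16.

Let $k-8\leq |K|\leq k$. For independent deletions $r$ and $s$ of $K$, let
$$\gamma_K(r,s)=\big[\,K^r\rightarrow K^{rs}\leftarrow K^s\,\big]\,.$$
If $r,s,t$ are pairwise independent, the three rectangles ending at $K^{rst}$ give
\begin{equation}\label{cocycle}
\gamma_K(r,s)\,\gamma_K(s,t)=\gamma_K(r,t)\,.
\end{equation}

For arbitrary deletions $r$ and $r'$, choose $s$ independent of both, and define
$$\gamma_K(r,r')=\gamma_K(r,s)\,\gamma_K(s,r')\,.$$
Given a second choice $s'$, Lemma \ref{many} provides $t$ independent of $r,r',s,s'$. By \eqref{cocycle}, both $s$ and $s'$ give the same class as $t$. So $\gamma_K$ is well defined, and \eqref{cocycle} holds for all triples.

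Two further identities hold. If $|K|<k$, then $r\,\gamma_K(r,r')=r'$. If $r$ and $r'$ are independent of an edge $a:K\rightarrow L$, then
\begin{equation}\label{natural}
a^r\,\gamma_L(r,r')=\gamma_K(r,r')\,a^{r'}\,.
\end{equation}
Both follow from rectangles when $r$ and $r'$ are independent. The general case follows by inserting a deletion independent of $r$, $r'$, and $a$.

For each $K$ with $|K|=k$, choose a deletion $r_K$, and let $F(K)=K^{r_K}$. For $|K|<k$, let $F(K)=K$. Define paths from $F(K)$ to $K^r$ by
$$\delta_K(r)=\begin{cases}\gamma_K(r_K,r) & \text{if } |K|=k\,,\\ r & \text{if } |K|<k\,.\end{cases}$$
In both cases, $\delta_K(r)\,\gamma_K(r,r')=\delta_K(r')$. For an edge $a:K\rightarrow L$ of $\X_k$ whose ends have at least $k-8$ vertices, let
\begin{equation}\label{functor}
F(a)=\delta_K(r)\,a^r\,\delta_L(r)^{-1}\,,
\end{equation}
where $r$ is independent of $a$. By \eqref{natural}, the choice of $r$ does not matter. If $a$ lies in $\X_{k-1}$, a rectangle shows $F(a)=a$. For all remaining edges, we also set $F(a)=a$.

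Let $Z$ be the boundary of a 2-cell of $\X_k$ not contained in $\X_{k-1}$. Every triangulation on $Z$ has at least $k-8$ vertices. Choose a single $r$ independent of $Z$. By \eqref{functor}, $F(Z)$ is conjugate to $Z^r$, a closed path of length at most 16 in $\X_{k-1}$. So $F$ respects the 2-cells. \qed

\subsection{Proof of Theorem \ref{fp}}

Let $k\geq n_0+8$. By Proposition \ref{retract}, each inclusion in the sequence
$$\X_k\subset \X_{k+1}\subset \X_{k+2}\subset\cdots$$
is injective on components and on fundamental groups. The union is $\X$. By Proposition \ref{sc}, $\X_k$ is connected and simply connected.

The group $\G_3$ acts on $\X_k$ with finite stabilizers and finitely many orbits of cells. A group admitting such an action on a connected and simply connected complex is finitely presented, see \cite{Br1}. \qed

\section{Simplicity}\label{secsimple}

\subsection{Discs}

A {\em disc} will mean a closed disc in $S^2$ which is a subcomplex of a marked triangulation. By the theorem of Alexander and Newman, every triangulated disc can be transformed into the cone over its boundary by stellar subdivisions at interior simplices and their inverses, see \cite{Al} and \cite[Section 3]{Li}. In dimension 2, stellar subdivisions are bisections and starrings. Therefore:
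\begin{enumerate}
\item[$(\dagger)$] Every piecewise integral homeomorphism between the boundaries of two discs extends to a piecewise integral homeomorphism of the discs.
\end{enumerate}

Any two triangulated arcs, or circles, become isomorphic after bisections. The closure of the complement of a disc is a disc. So every orientation preserving, piecewise integral homeomorphism between discs extends to an element of $\G_3^+$, and $\G_3^+$ acts transitively on discs. In particular, the action on $S^2$ is minimal.

\begin{lemma}\label{band}
Let $g\in \G_3^+$, and let $D$ and $E$ be discs with $E$ disjoint from $D\cup gD$. There exists $h\in \G_3^+$ which agrees with $g$ on $D$ and with the identity on $E$.
\end{lemma}

\pf Join $E$ to $D$ by a polygonal band attached along arcs $\alpha\subset\partial E$ and $\beta\subset \partial D$. Join $E$ to $gD$ by a band attached along $\alpha$ and $g\beta$. Extend the given maps to the sides of the first band. Then use $(\dagger)$ to extend over the band and over the complementary disc. \qed

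\subsection{Normal subgroups}

Let $\G_D\subset \G_3^+$ be the subgroup of elements which are the identity outside the disc $D$. These subgroups generate $\G_3^+$: given $g$, apply Lemma \ref{band} to a small disc and write $g=h\cdot h^{-1}g$.

\begin{proposition}\label{normal}
If $H\subset \G_3^+$ is a nontrivial normal subgroup, then $\G_3^+/H$ is abelian.
\end{proposition}

\pf Choose $t\in H$ and a disc $U$ disjoint from $tU$. For $a,b\in \G_U$,
$$[a,b]=\big[[a,t],b\big]\in H\,.$$
By transitivity on discs, the image of every $\G_D$ in $\G_3^+/H$ is abelian.

Let $a\in \G_D$ and $b\in \G_{D'}$. Choose $g$ for which $gD$ is disjoint from $D'$ and so small that $D\cup gD\neq S^2$. Choose $E$ and $h$ as in Lemma \ref{band}. Both $a$ and $h$ are the identity on $E$, so
$$a\equiv hah^{-1} \mod H\,.$$
The element $hah^{-1}\in \G_{gD}$ commutes with $b$. Hence the generators of $\G_3^+$ commute modulo $H$. \qed

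\subsection{Bistellar cycles}

Let $\chi:\G_3^+\rightarrow A$ be the abelianization, written additively. We must prove $\chi=0$.

\begin{lemma}\label{torsion}
If $g\in \G_3^+$ fixes a marked triangulation, then $\chi(g)=0$.
\end{lemma}

\pf Let $n\geq 2$ be the order of $g$. The quotient map $S^2\rightarrow S^2/\langle g\rangle$ is a cyclic cover with two branch points, and is simplicial after two barycentric subdivisions. The lifts of a simple edge path joining the branch points cut $S^2$ into $n$ discs. After replacing $g$ by another generator of $\langle g\rangle$, we may assume $g$ advances the discs by one step.

Any two such elements of order $n$ are conjugate in $\G_3^+$: identify the arcs equivariantly, extend over one disc by $(\dagger)$, and extend equivariantly to the others. In particular, $\chi$ takes a single value on all simplicial involutions.

One such element of order $n$ is a rotation of the bipyramid over a $2n$-gon. It is a product of two half-turns $\sigma$ and $\sigma'$. So $\chi(g)=\chi(\sigma)+\chi(\sigma')=2\chi(\sigma)=0$. \qed

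The {\em bistellar moves} are the flips, the starrings, and their inverses. Let $\Gamma$ be the graph whose vertices are the isomorphism classes of oriented triangulations and whose oriented edges are the isomorphism classes of bistellar moves. Inverse moves give opposite orientations of an edge. Moves isomorphic to their own inverses are omitted.

We use the following result of Gaifullin \cite{Ga}. See \cite{Go} for the complete list of cycles and an algorithmic proof.

\begin{theorem}[Gaifullin]\label{gai}
The group $H_1(\Gamma,\Z)$ is generated by cycles of two kinds:
\begin{enumerate}
\item[(i)] squares formed by two commuting moves which change no common triangle,
\item[(ii)] three types of cycles which take place inside a triangle, a quadrilateral, and a pentagon respectively. In each, the triangulation of the disc returns to its initial state and has at most five vertices throughout.
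\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{simple}}

By Lemma \ref{torsion}, there is an $A$-valued function $\Phi$ on marked triangulations which satisfies
\begin{equation}\label{equiv}
\Phi(gK)=\Phi(K)+\chi(g)\,.
\end{equation}
The change of $\Phi$ along a bistellar move is invariant under $\G_3^+$. If $g$ carries a move to its inverse, the move is a flip and $g$ fixes the common bisection, so the change $\chi(g)$ vanishes. We obtain a 1-cochain $c$ on $\Gamma$. We claim $c$ vanishes on all cycles.

\medskip
\noindent $\bullet$ The squares of Theorem \ref{gai}(i) lift to closed paths of marked triangulations, so $c$ vanishes on them.

\medskip
\noindent $\bullet$ Let $\Gamma_6\subset\Gamma$ be the full subgraph on triangulations with at most 6 vertices. There are four of these: the tetrahedron, the triangular bipyramid $B$, the starring $S$ of $B$, and the octahedron. Each has an orientation reversing automorphism.

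Rotations act transitively on the triangles of the tetrahedron, on the triangles of $B$, on the flippable edges of $B$, and on the edges of the octahedron. So $\Gamma_6$ is a path together with any loops given by flips from $S$ to $S$. These are the flips of the four edges joining a vertex of degree 4 to a vertex of degree 5. They form two orbits under the rotation of $S$, and so give at most one loop.

Consider the square formed by flipping an equatorial edge of $B$ and starring a triangle which does not contain that edge. The two starrings cancel, and the flip of $B$ is isomorphic to its inverse. The fourth side is a flip from $S$ to $S$, on which $c$ must then vanish. Hence $c$ vanishes on every cycle of $\Gamma_6$.

\medskip
\noindent $\bullet$ A cycle of Theorem \ref{gai}(ii) in a disc $D$ lifts to a path from $K$ to $gK$ with $g\in \G_D$. The value of $c$ on the cycle is $\chi(g)$. By $(\dagger)$, the conjugacy class of $g$ does not depend upon the triangulation outside $D$. So we may take the complement of $D$ to be the cone over $\partial D$. The cycle then lies in $\Gamma_6$, and $c$ vanishes on it.

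\medskip
By Theorem \ref{gai}, $c$ is a coboundary. After subtracting an invariant function from $\Phi$, we may assume $\Phi$ is unchanged by bistellar moves.

The bisection of an edge $e$ is isomorphic to the result of starring a triangle on $e$ and then flipping $e$. The two markings differ by an element supported in the two triangles on $e$. By $(\dagger)$, these elements are all conjugate. So every bisection changes $\Phi$ by the same constant $\kappa\in A$.

By case (iii) in the proof of Proposition \ref{push}, a starring followed by a bisection can equal a composition of two bisections. Hence $\kappa=2\kappa$, and $\kappa=0$.

Since $\X$ is connected, $\Phi$ is constant. By \eqref{equiv}, $\chi=0$, so $\G_3^+$ is perfect. By Proposition \ref{normal}, $\G_3^+$ is simple. \qed

\end{document}
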